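\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\fl}{\mathfrak{l}}

\begin{document}
\title[Compressible Euler equations with unbounded vorticity]{Existence and Non-Uniqueness for Two-Dimensional Compressible Euler Equations with Unbounded Vorticity}
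\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct local solutions of the two-dimensional compressible Euler equations when the logarithmic density and the gradient part of the velocity belong to $H^{\frac{11}{6}+}$ and the $L^p$ norms of the vorticity grow at most like a power of $p$. No derivative of the vorticity is assumed, and every datum in the critical space $H^2$ is covered. We then show that uniqueness fails in this class. For every pressure law there is a compactly supported stationary solution, lying in $H^s$ for all $s<2$, which is the initial value of a continuum of other solutions. These solutions belong to $W^{1,p}$ for all $p<\infty$, have no shocks, conserve energy, and are not driven by any force.

Existence rests on a normal form, which shows that a vortical flow changes the frequency of a sound wave far more slowly than its gradient suggests. Non-uniqueness comes from a cascade of instabilities through concentric vortex rings, which survives the presence of sound.
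\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A barotropic gas in the plane with density $\varrho>0$ and velocity $v$ is governed by
\begin{equation}\label{cons}
\partial_t\varrho+\Div(\varrho v)=0,\qquad \partial_t(\varrho v)+\Div(\varrho v\otimes v)+\nabla\mathsf p(\varrho)=0 .
\end{equation}
We allow any smooth pressure law with $\mathsf p'>0$ on $(0,\infty)$. In terms of the logarithmic density $\rho=\log\varrho$, the sound speed $c=\sqrt{\mathsf p'(\varrho)}$ and the material derivative $\T=\partial_t+v\cdot\nabla$, the Cauchy problem reads
\begin{equation}\label{CE}
\T\rho+\Div v=0,\qquad \T v+c^2\nabla\rho=0,\qquad (\rho,v)|_{t=0}=(\rho_0,v_0).
\end{equation}
The vorticity $\omega=\curl v$ satisfies $\partial_t\omega+\Div(v\omega)=0$, so the specific vorticity $w=e^{-\rho}\omega$ is transported.

Problem \eqref{CE} is locally well-posed in $H^s(\R^2)$ for $s>2$, see Majda \cite{M}. For irrotational flow the dispersion of sound lowers this exponent. The Strichartz estimates of Bahouri--Chemin \cite{BC2} and Tataru \cite{T} led to the theorem of Smith and Tataru \cite{ST}, which requires $s>\frac74$; counterexamples at $s=\frac74$ are due to Ohlmann \cite{O} and An--Chen--Yin \cite{ACY}. Starting from the wave-transport formulation of Luk and Speck \cite{LS}, vorticity was included in three dimensions by Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Wang \cite{W} and Andersson--Zhang \cite{AZ}, and in two dimensions by Zhang \cite{Z1,Z2,Z3}. The latest of these papers \cite{Z3} gives existence and uniqueness for
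\begin{equation}\label{zhang}
(\rho_0,v_0)\in H^{\frac74+},\qquad w_0\in H^{\frac32},\qquad\nabla w_0\in L^8,
\end{equation}
and asks how much regularity is really needed. All these results keep the velocity in $L^1_tW^{1,\infty}_x$, and they pay for it with extra derivatives of the vorticity.

For the incompressible equations much is known beyond the Lipschitz class. Bounded vorticity gives existence and uniqueness (Yudovich \cite{Y}), and vorticity in $L^p$ still gives existence (DiPerna--Majda \cite{DM}), although the problem is ill-posed in $H^2$ (Bourgain--Li \cite{BL}). Vishik \cite{V} disproved uniqueness for $L^p$ vorticity in the presence of a force; see also \cite{ABC,CFMS}. The force was removed in 2026 by Choi \cite{Ch}, Hou--Qin--Song--Zhang \cite{H1,H2} and Coiculescu \cite{Co}, by means of cascades of instabilities running from small to large scales.

For the compressible equations, a Lipschitz solution is unique among admissible weak solutions, by the theorem of Dafermos and DiPerna \cite{Da,Di}; see \cite{FGJ} for a one-sided refinement. Convex integration gives non-unique bounded admissible solutions (De Lellis--Sz\'ekelyhidi \cite{DS}, Chiodaroli--De Lellis--Kreml \cite{CDK}) and, in three dimensions, non-unique entropy solutions of class $C^{\frac17-}$ (Giri--Kwon \cite{GK}). Mao and Qu \cite{MQ} proved an Onsager-type theorem for weak solutions that are not subject to the entropy inequality. For the wide range between these solutions and the Lipschitz ones, we have found in the literature neither a general existence theorem nor a pair of solutions of \eqref{CE} with the same datum.

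\subsection{Motivation}
We ask what happens if the extra regularity of the vorticity in \eqref{zhang} is given up altogether. Is there still a solution, and do the data determine it? The two questions are linked. An incompressible cascade is built from smooth approximations, which exist for all time however violent their small scales become. In a gas, a small vortex that has broken up keeps moving for an unbounded number of its own turnover times. Meanwhile it emits and refracts sound, and one must show that no shock forms. This calls for an existence theory with unbounded vorticity.

Let us explain heuristically why such a theory is possible. Write $v=a+u$, where $a$ is a gradient and $u$ is divergence free, and suppose that $\|\omega\|_{L^p}\lesssim p^\beta$. A sound wave with wave vector $\xi$, $|\xi|\simeq\lambda$, sees a strain of size $(\log\lambda)^{\beta+1}$. Along a ray, $u$ contributes
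\[
-\hat\xi\cdot(\hat\xi\cdot\nabla)u,\qquad\hat\xi=\xi/|\xi|,
\]
to the rate of change of $\log|\xi|$. Gronwall's inequality then loses the factor $\exp(t(\log\lambda)^{\beta+1})$, which exceeds every power of $\lambda$ when $\beta>0$. However, vortices move with the fluid and sound passes through them. Hence the last expression is, to leading order, the derivative along the ray of the Doppler shift $-\hat\xi\cdot u/c$. We use this only for the frequencies of $u$ above a threshold $\mu$. The error is $\mu^{-1/2}(\log\lambda)^C$, and it is harmless if $\mu$ is a large power of $\log\lambda$. The frequencies below $\mu$ produce the strain $(\log\log\lambda)^{\beta+1}$, which costs an arbitrarily small power of $\lambda$. We implement this with a normal form \cite{Sh}, in the guise of a modified energy \cite{HITW}, and with a Sobolev exponent that decreases in time, as in \cite{BC1,CL}.

For non-uniqueness we use concentric vortex rings with radii $r_n\to0$ and strengths $A_n\to\infty$. Together they form a stationary flow. Each ring is unstable, and when it breaks up it excites the next larger one. The idea of such a cascade is due to \cite{Ch,H1,H2,Co}. Our version is closest to \cite{H2}, where nearly equal time scales of neighbouring vortices are also used to make the transfer nonzero. Radial data appear in \cite{Co}, and \cite{H2} reports that concentric profiles are used in a further manuscript. The theorems of these papers do not apply to a gas, so we prove a cascade statement that tolerates any sufficiently flat perturbation of the velocity. The existence theory shows that $\nabla a$ is H\"older continuous. By symmetry, sound then acts on the small rings as a pure dilation plus such a perturbation, and the dilation is removed by a change of variables.

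\subsection{Notations}
\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(\R^2)$, $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R^2)$, and $\partial=(\partial_t,\nabla)$.
\item $K(x)=x^\perp/(2\pi|x|^2)$ is the Biot--Savart kernel. We always write
\[
v=a+u,\qquad a=\nabla\Delta^{-1}\Div v,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\]
\item The frequencies $\lambda,\kappa,\mu,\nu\ge2$ are dyadic, and $\ell=\log\lambda$. The multiplier $P_{\le\lambda}$ has a smooth radial symbol, depending only on $\xi/\lambda$, equal to $1$ for $|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. We set $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and
\[
\|f\|_{(s)}=\max\Big\{\|f\|_2,\ \sup_{\lambda\ge2}\lambda^s\|P_\lambda f\|_2\Big\}.
\]
This is a norm on $B^s_{2,\infty}$, and $H^s\subset B^s_{2,\infty}\subset H^{s'}$ for $s'<s$.
\item A \emph{multiplier of scale $\lambda$} has a scalar or matrix symbol $\mathsf s(\xi/\lambda)$, with $\mathsf s\in C_c^\infty(\R^2)$ independent of $\lambda$.
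\item Data and solutions of \eqref{CE} are called \emph{smooth} if they belong to every $H^k$.
\item A function or vector field is \emph{$m$-fold symmetric} if it is invariant under the rotation by $2\pi/m$. Polar coordinates are $(r,\theta)$.
\end{itemize}

\subsection{Statement of the result}
\begin{definition}
A \emph{strong solution} on $[0,T]$ is a pair $(\rho,v)\in (H^1\cap W^{1,8})((0,T)\times\R^2)$ that satisfies \eqref{CE} almost everywhere.
\end{definition}
Strong solutions are bounded and continuous. By the chain rule they satisfy \eqref{cons} and the local conservation of energy,
\begin{equation}\label{energy}
\partial_t\mathcal E+\Div\big((\mathcal E+\mathsf p)v\big)=0,\qquad \mathcal E=\tfrac12\varrho|v|^2+\varrho\int_1^\varrho\frac{\mathsf p(\tau)}{\tau^2}\,d\tau .
\end{equation}
An \emph{admissible weak solution} is a bounded pair $(\rho,v)$ that satisfies \eqref{cons}, and \eqref{energy} with the sign $\le$, in distributions up to the initial time.

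\begin{theorem}\label{thm1}
Let $\frac{11}6<s\le2$, $\beta\ge0$ and $M_0>0$. There is $T>0$, depending only on $s,\beta,M_0$ and the pressure law, such that \eqref{CE} has a strong solution on $[0,T]$ whenever
\begin{equation}\label{data}
\|\rho_0\|_{H^s}+\|v_0\|_2+\|\Div v_0\|_{H^{s-1}}+\sup_{2\le p<\infty}p^{-\beta}\|\omega_0\|_p\le M_0 .
\end{equation}
This solution has the following properties.
\begin{enumerate}
\item $\rho,a\in C([0,T];H^{s'})$ for all $s'<s$, and $\|\omega(t)\|_p\le eM_0p^\beta$ for $2\le p<\infty$.
\item $\nabla\rho,\nabla a\in L^4([0,T];C^\alpha)$ for all $0<\alpha<s-\frac{11}6$.
\item If the data are smooth, then so is the solution.
\end{enumerate}
\end{theorem}

The second theorem is our main result.

\begin{theorem}\label{thm2}
Let $T>0$. There are a compactly supported, rotationally symmetric stationary solution $(\bar\rho,\bar v)$ and compactly supported strong solutions $(\rho^\vartheta,v^\vartheta)$, $0\le\vartheta<1$, on $[0,T]$, all with the initial value $(\bar\rho,\bar v)$, such that the following holds.
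\begin{enumerate}
\item $(\bar\rho,\bar v)$ is $C^\infty$ away from the origin, belongs to $H^s$ for all $s<2$, and satisfies \eqref{data} with $s=2$ and some $\beta,M_0$.
\item $(\rho^\vartheta,v^\vartheta)\in W^{1,p}((0,T)\times\R^2)$ for all $p<\infty$. In particular it is H\"older continuous with every exponent less than $1$. It also has properties \textup{(1)} and \textup{(2)} of Theorem \ref{thm1} with $s=2$.
\item For every $t>0$, the restrictions of the $(\rho^\vartheta,v^\vartheta)$ to $[0,t]$ are pairwise distinct, and none of them is stationary.
\end{enumerate}
For any given $s<2$, the norm $\|(\bar\rho,\bar v)\|_{H^s}$ can be taken arbitrarily small.
\end{theorem}

At the exponent $s=2$ itself we obtain the following.

\begin{corollary}\label{cor}
For each open ball in $H^2(\R^2)$ there is $T>0$ such that every datum $(\rho_0,v_0)$ in the ball has a strong solution on $[0,T]$. For data in a dense $G_\delta$ subset of the ball, it is the only admissible weak solution on $[0,T]$.
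\end{corollary}

\begin{remark}
\begin{enumerate}
\item Uniqueness holds for Lipschitz solutions, and hence for data in $H^s$ with $s>2$. By Theorem \ref{thm2} it fails in every $W^{1,p}$ with $p<\infty$, and for data in every $H^s$ with $s<2$. In particular, the conditions on $w_0$ in \eqref{zhang} cannot be dropped.
\item Since \eqref{energy} is an identity, no condition on the production of entropy selects one of these solutions. With constant entropy they also solve the full Euler system. Being compactly supported, they give examples on flat tori of every dimension $d\ge2$.
\item Theorem \ref{thm1} asks more of the acoustic part than \eqref{zhang} does, so it does not contain the result of \cite{Z3}. It also allows an arbitrarily small loss of derivatives. In Theorem \ref{thm2} the exponent $\beta$ is large, and we do not claim that $v^\vartheta(t)$ stays in $H^s$ for $s>1$. We do not know whether uniqueness can fail for data in $H^2$.
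\end{enumerate}
\end{remark}

\subsection{Outline of the paper}
Section \ref{s2} collects the structure of the equations and introduces a good unknown. Section \ref{s3} derives Theorem \ref{thm1} and Corollary \ref{cor} from an energy estimate and a Strichartz estimate, which are proved in Sections \ref{s4} and \ref{s5}. Section \ref{s6} reduces Theorem \ref{thm2} to a statement on the vorticity equation. That statement is proved in Section \ref{s8}, after the study of a single ring in Section \ref{s7}.

\section{Structures and commutator estimates}\label{s2}

\subsection{Good formulations}
Put $q=\int_0^\rho c\,d\rho$, and regard $c$ as a function of $q$. In Sections \ref{s2}, \ref{s4} and \ref{s5} we assume that $c$ is smooth, positive, and constant for large $q$ and for large $-q$. This is justified in Section \ref{s3}. Define
\[
L(q,v)=(\Div v,\nabla q),\qquad \Pi(q,v)=(q,\nabla\Delta^{-1}\Div v).
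\]
Then $L$ is skew-adjoint, $\Pi$ is an orthogonal projection, $L\Pi=\Pi L=L$ and $L^2=\Delta\Pi$. With $U=(q,v)$, the system \eqref{CE} becomes
\begin{equation}\label{sym}
(\T+cL)U=0 .
\end{equation}
The acoustic part of $U$ is $z=\Pi U=(q,a)$. We set
\[
\gamma(t)=1+\|\nabla z(t)\|_\infty,
\]
where the size of a matrix is the sum of the absolute values of its entries, so that $|\Div v|\le\gamma$. Note that $|\nabla c|+|\T c|\lesssim\gamma$. Integration by parts gives, for any $\R^3$-valued field $Z$,
\begin{equation}\label{L2}
\Big|\frac{d}{dt}\frac12\|Z\|_2^2-\langle Z,(\T+cL)Z\rangle\Big|\le C\gamma\|Z\|_2^2,
\end{equation}
with $C$ depending only on the function $c$.

\begin{definition}
$\mathcal H(M_1)$ is the set of smooth solutions of \eqref{sym}, on an interval $[0,T]$ with $T\le1$, such that $\int_0^T\gamma\,dt\le1$ and, at all times,
\[
\|U\|_2+\|\nabla z\|_2+\|\nabla z\|_8+\sup_{2\le p<\infty}p^{-\beta}\|\omega\|_p\le M_1 .
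\]
\end{definition}
In the rest of this section, and in Sections \ref{s4} and \ref{s5}, $U\in\mathcal H(M_1)$ and $B=\beta+1$. Implicit constants may depend on $M_1$, $\beta$, the function $c$ and the fixed exponents, but not on $T$ or on any frequency.

\begin{lemma}\label{vel}
At each time,
\begin{gather}
\|U\|_{C^{3/4}}+\|\nabla U\|_2+\|\nabla U\|_8\lesssim1,\label{v1}\\
\|\nabla P_{\le\lambda}u\|_\infty+\lambda\|u-P_{\le\lambda}u\|_\infty\lesssim\ell^B,\label{v2}\\
\|\T\nabla u\|_4+\|\T\nabla z+c\nabla Lz\|_4\lesssim1 .\label{v3}
\end{gather}
Moreover, $b=u-P_{\le\mu}u$ satisfies
\begin{equation}\label{v4}
\|b\|_\infty+\|\T b\|_\infty\lesssim\mu^{-1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The Calder\'on--Zygmund inequality gives $\|\nabla u\|_p\lesssim p^B$ for $p\ge2$, and \eqref{v1} follows. Bernstein's inequality with $p\simeq\ell$ gives the first bound in \eqref{v2}. The second follows by summing over the frequencies above $\lambda$.

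Since $c\nabla q$ is a gradient, $\T u+\T a$ is curl free. Therefore
\[
\Div\T u=\partial_iv^j\partial_ju^i,\qquad \curl\T u=-\curl\T a=\partial_2v^j\partial_ja^1-\partial_1v^j\partial_ja^2 .
\]
Thus $\|\nabla\T u\|_4\lesssim\|\nabla v\|_8^2\lesssim1$, and so $\|\T\nabla u\|_4\lesssim1$. Differentiating \eqref{sym} shows that $\T\nabla U+c\nabla Lz=O(|\nabla U|^2)$. This proves \eqref{v3}.

The bound for $b$ follows from \eqref{v1}. If $k$ is the kernel of $P_{\le\mu}$, then
\[
\T b(x)=(1-P_{\le\mu})\T u(x)-\int k(y)\big(v(x)-v(x-y)\big)\cdot\nabla u(x-y)\,dy .
\]
The first term is $O(\mu^{-1/2}\|\nabla\T u\|_4)$. The second is at most a constant times $\||y|^{3/4}k\|_{8/7}\|\nabla u\|_8\lesssim\mu^{-1/2}$.
\end{proof}

\subsection{Commutator estimates}
By \eqref{v2}, for every $\lambda$,
\begin{equation}\label{mod}
|u(x)-u(x-y)|\lesssim\ell^B(|y|+\lambda^{-1}),\qquad |v(x)-v(x-y)|\lesssim\gamma\ell^B(|y|+\lambda^{-1}).
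\end{equation}
\begin{lemma}\label{comm}
Let $S$ be a multiplier of scale $\lambda$ and $1\le p\le\infty$. Then
\begin{gather}
\|[\T,S]f\|_p\lesssim\gamma\ell^B\|f\|_p,\qquad \|[u\cdot\nabla,S]f\|_p\lesssim\ell^B\|f\|_p,\label{c1}\\
\lambda\|[c,S]f\|_p+\|[c,S]\nabla f\|_p\lesssim\gamma\|f\|_p .\label{c2}
\end{gather}
If the symbol of $S$ vanishes near the origin and $1<s<2$, then
\begin{equation}\label{c3}
\|[f,S]\nabla g\|_2\lesssim\lambda^{-s}\big(\|\nabla f\|_\infty\|g\|_{(s)}+\|\nabla g\|_\infty\|f\|_{(s)}\big).
\end{equation}
\end{lemma}
\begin{proof}
If $k$ is the kernel of $S$, then
\[
[v\cdot\nabla,S]f(x)=\int\Big(\big(v(x)-v(x-y)\big)\cdot\nabla k(y)+\Div v(x-y)\,k(y)\Big)f(x-y)\,dy .
\]
Together with \eqref{mod} this gives \eqref{c1}, and \eqref{c2} is proved in the same way. For \eqref{c3}, split $f$ at a small multiple of $\lambda$. The low part interacts only with the frequencies $\simeq\lambda$ of $g$, and is treated as in \eqref{c2}. The high part has $L^2$ norm $O(\lambda^{-s}\|f\|_{(s)})$.
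\end{proof}

\subsection{A good unknown}
Fix $1<s_1<s_2<2$. For $s\in[s_1,s_2]$ put $N=1+\|z\|_{(s)}$; all estimates below are uniform in $s$. Let $k_1=B/(2-s_2)$, and let $\kappa=\kappa(\lambda)$ be the largest dyadic number not exceeding $\lambda\ell^{-k_1}$. For large $\lambda$ we have $\lambda^{1/2}\le\kappa\le\lambda/64$, and we set
\[
z^\flat=P_{\le\kappa}z,\qquad z^\sharp=\sum_{\kappa<\nu\le\lambda^2/\kappa}P_\nu z,\qquad\Pi_\lambda=P_\lambda\Pi .
\]
For a divergence free field $b$ and $Y=(\sq,\sa)$, define
\[
\mathcal B(b,Y)=[b\cdot\nabla,\Pi_\lambda]Y-\Pi_\lambda(0,\sa\cdot\nabla b).
\]
By \eqref{v2} and \eqref{c1},
\begin{equation}\label{Bcrude}
\|\mathcal B(u,Y)\|_2\lesssim\ell^B\|Y\|_2\qquad\text{if $\widehat Y$ is supported in $|\xi|\le\lambda^2$.}
\end{equation}

The vorticity forces $P_\lambda z$ by terms of size $\lambda^{-1}$, which is much larger than $\lambda^{-s}$. These terms move with the fluid, and the next lemma removes them.

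\begin{lemma}\label{good}
For large $\lambda$ there is a field $Z_\lambda=\Pi Z_\lambda$, independent of $s\in[s_1,s_2]$ and with Fourier support in $\lambda/4\le|\xi|\le4\lambda$, such that
\begin{gather}
\|Z_\lambda-P_\lambda z\|_2\lesssim\lambda^{-2},\qquad\|Z_\lambda-P_\lambda z\|_\infty\lesssim\lambda^{-3/2},\label{g1}\\
\|(\T+cL)Z_\lambda-\mathcal B(u,z^\sharp)\|_2\lesssim\gamma\lambda^{-s}N,\label{g2}\\
\|(\T+cL)Z_\lambda\|_2\lesssim\gamma\ell^{B+2k_1}\lambda^{-s}N .\label{g3}
\end{gather}
\end{lemma}
\begin{proof}
Apply $\Pi_\lambda$ to \eqref{sym}. Since $\Pi_\lambda(0,u)=0$,
\[
(\T+cL)P_\lambda z=\mathcal B(u,z)-\Pi_\lambda(0,u\cdot\nabla u)+[a\cdot\nabla,\Pi_\lambda]z+[c,\Pi_\lambda]Lz .
\]
The last two terms are $O(\gamma\lambda^{-s}N)$ in $L^2$, by \eqref{c3} and the composition estimate $\|c(q)-c(0)\|_{(s)}\lesssim\|q\|_{(s)}$, see \cite{BCD}. If $\nu>\lambda^2/\kappa$, only the frequencies $\simeq\nu$ of $u$ contribute to $\mathcal B(u,P_\nu z)$. By \eqref{v2}, the sum of these terms is at most a constant times
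\[
\sum_{\nu>\lambda^2/\kappa}(\log\nu)^B\nu^{-s}N\lesssim\ell^B(\kappa/\lambda)^s\lambda^{-s}N\le\lambda^{-s}N .
\]
Hence
\begin{equation}\label{pre}
(\T+cL)P_\lambda z=\mathcal B(u,z^\sharp)+F+O_{L^2}(\gamma\lambda^{-s}N),
\end{equation}
where, with $z^\flat=(q^\flat,a^\flat)$,
\[
F=-\Pi_\lambda\big(u\cdot\nabla z^\flat+(0,a^\flat\cdot\nabla u)+(0,u\cdot\nabla u)\big).
\]
In the first two terms of $F$, only the frequencies $\simeq\lambda$ of $u$ contribute. Also $\Div(f\cdot\nabla u)=\partial_if^j\partial_ju^i$ for every field $f$. Consequently $F$ is a finite sum of terms $\lambda^{-1}S(X_1X_2)$, in which $X_1,X_2$ are components of
\[
(\nabla u,\nabla u)\qquad\text{or of}\qquad(S'\nabla u,\nabla z^\flat),
\]
and $S,S'$ are multipliers of scale $\lambda$. By \eqref{v1} and Bernstein's inequality,
\begin{equation}\label{F1}
\|F\|_2\lesssim\lambda^{-1},\qquad\|F\|_\infty\lesssim\lambda^{-1/2}.
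\end{equation}
By \eqref{v3}, \eqref{c1} and \eqref{c2},
\[
\|\T S'\nabla u\|_4+\|\T\nabla z^\flat+c\nabla Lz^\flat\|_4\lesssim\gamma\ell^B .
\]
Moreover $\|S'\nabla u\|_\infty\lesssim\ell^B$ and $\|\nabla Lz^\flat\|_2\lesssim\kappa^{2-s}N$. The Leibniz rule, \eqref{c1} and the choice of $k_1$ now give
\begin{equation}\label{F2}
\|\T F\|_2\lesssim\lambda^{-1}\ell^B\big(\gamma+\kappa^{2-s}N\big)\lesssim\gamma\lambda^{1-s}N .
\end{equation}

Let $\tilde P_\lambda=P_{\le2\lambda}-P_{\le\lambda/4}$, and put
\[
R=\Delta^{-1}L\tilde P_\lambda(F/c),\qquad Z_\lambda=P_\lambda z-R .
\]
The operator $\lambda\Delta^{-1}L\tilde P_\lambda$ is a multiplier of scale $\lambda$, so \eqref{F1} gives \eqref{g1}. Since $\tilde P_\lambda\Pi F=F$, \eqref{c2} gives
\[
cLR=F+[c,\tilde P_\lambda\Pi](F/c)=F+O_{L^2}(\gamma\lambda^{-2}).
\]
By \eqref{c1}, \eqref{F1} and \eqref{F2}, $\|\T R\|_2\lesssim\gamma\lambda^{-s}N$. With \eqref{pre} this proves \eqref{g2}. Finally, \eqref{g3} follows from \eqref{g2}, \eqref{Bcrude} and $\|z^\sharp\|_2\lesssim\kappa^{-s}N$.
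\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}

\subsection{A reduction to smooth initial data}
\begin{proposition}\label{smooth}
Let $s,\beta,M_0$ be as in Theorem \ref{thm1}. There is $T>0$ such that every smooth datum satisfying \eqref{data} has a smooth solution on $[0,T]$, with $\int_0^T\gamma\,dt\le1$ and $\|\omega(t)\|_p\le eM_0p^\beta$. For $s'<s$ and $0<\alpha<s-\frac{11}6$,
\[
\|U\|_{L^\infty_tL^2_x}+\|z\|_{L^\infty_tH^{s'}_x}+\|\nabla z\|_{L^4_tC^\alpha_x}\le C(s,s',\alpha,\beta,M_0).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1} by using Proposition \ref{smooth}]
Convolution with a nonnegative mollifier preserves \eqref{data}. Consider, more generally, any sequence of smooth data that satisfy \eqref{data} and converge in $L^2$ to $(\rho_0,v_0)$. By Proposition \ref{smooth} and \eqref{sym}, the corresponding $U$ and $\partial U$ are bounded in $L^\infty_t(L^2\cap L^8)$. Along a subsequence, $U$ converges locally uniformly and $\partial U$ converges weakly. So the limit is a strong solution, and it inherits all the bounds. Its acoustic part is Lipschitz in time with values in $L^2$, hence continuous with values in $H^{s'}$ by interpolation. The statements on $q$ pass to $\rho$ by composition.
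\end{proof}

\subsection{A bootstrap argument}
Proposition \ref{smooth} rests on the following two estimates.

\begin{proposition}\label{propE}
Let $U\in\mathcal H(M_1)$ and $1<s_1<s_2<2$. Then
\[
\sup_{[0,T]}\|z\|_{(s_1)}\le2\|z(0)\|_{(s_2)}+2+C(M_1,\beta,s_1,s_2)\,T .
\]
\end{proposition}

\begin{proposition}\label{propS}
Let $U\in\mathcal H(M_1)$, $s_1<2$ and $0<\alpha<s_1-\frac{11}6$. Then
\[
\|\nabla z\|_{L^4([0,T];C^\alpha)}\le C(M_1,\beta,s_1,\alpha)\Big(1+\sup_{[0,T]}\|z\|_{(s_1)}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smooth} by using Propositions \ref{propE} and \ref{propS}]
We have $\|\rho_0\|_\infty\le CM_0$. As long as $\int\gamma\,dt\le1$, the first equation in \eqref{CE} gives $|\rho|\le CM_0+1$. We may therefore modify the pressure outside this range, so that $c$ is as in Section \ref{s2}.

Fix $\frac{11}6<s_1<s_2<s$. Choose $R$, depending only on these exponents and $M_0$, with $R\ge2\|z(0)\|_{(s_2)}+4$. Suppose that the smooth solution exists on $[0,T]$, $T\le1$, and satisfies
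\begin{equation}\label{boot}
\sup_{[0,T]}\|z\|_{(s_1)}\le R,\qquad\int_0^T\gamma\,dt\le1 .
\end{equation}
The vorticity equation gives $\|\omega(t)\|_p\le e\|\omega_0\|_p$ for $2\le p\le\infty$, and \eqref{L2} bounds $\|U\|_2$. As $s_1>\frac74$, it follows that $U\in\mathcal H(M_1)$ with $M_1$ depending only on $R$, $M_0$ and the exponents. The two propositions and H\"older's inequality then give
\[
\sup_{[0,T]}\|z\|_{(s_1)}\le R-2+CT,\qquad\int_0^T\gamma\,dt\le T+CT^{3/4}.
\]
Both bounds improve \eqref{boot} if $T\le T_0(s,\beta,M_0)$. So \eqref{boot} holds on $[0,T_0]$ for as long as the smooth solution exists.

For smooth data, $\|\omega\|_\infty$ stays bounded. The classical estimates \cite{M,BKM}
\[
\frac{d}{dt}\|U\|_{H^k}\le C_k\|\nabla U\|_\infty\|U\|_{H^k},\qquad
\|\nabla u\|_\infty\le C\big(1+\|\omega\|_2+\|\omega\|_\infty\log(e+\|U\|_{H^3})\big)
\]
and Gronwall's inequality show that the solution stays smooth on $[0,T_0]$. The bounds for general $s'$ and $\alpha$ follow by applying the two propositions again, with the same $M_1$ and with $s_1,s_2$ close to $s$.
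\end{proof}

\subsection{Proof of Corollary \ref{cor}}
Since $\|\omega_0\|_p\le C\sqrt p\,\|\omega_0\|_{H^1}$, existence is the case $s=2$, $\beta=\frac12$ of Theorem \ref{thm1}. For uniqueness we use a Baire category argument, of a kind known for the incompressible equations \cite{Li}. Let $V_0$ be a smooth datum in the ball, and let $V$ be its solution, which is smooth on $[0,T]$. By \cite[Theorem 5.2.1]{Da}, every admissible weak solution $V'$ with $|V'|\le k$ and datum $V_0'$ satisfies
\[
\|V'-V\|_{L^\infty([0,T];L^2)}\le C(V_0,k)\|V_0'-V_0\|_2 .
\]
Let $G_k$ be the set of $V_0'$ in the ball for which the right side is less than $1/k$ for some smooth $V_0$ in the ball. Each $G_k$ is open and dense. Two admissible weak solutions with a common datum in $\bigcap_kG_k$ are within distance $2/k$ for all large $k$, so they coincide.\qed

\section{The proof of Proposition \ref{propE}: a normal form}\label{s4}
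Let $\lambda$ be large. In this section $\ell^C$ denotes a power of $\ell$ whose exponent depends only on $B$ and $k_1$. Put
\[
Y=\sum_{\kappa<\nu\le\lambda^2/\kappa}Z_\nu=(\sq,\sa),\qquad\sa=\nabla\phi .
\]
Then $\Pi Y=Y$, and $\widehat Y$ is supported in $|\xi|\le8\lambda\ell^{k_1}$. By Lemma \ref{good},
\begin{equation}\label{Y}
\|Y-z^\sharp\|_2\lesssim\ell^C\lambda^{-2},\qquad \|Y\|_2+\lambda^{-1}\|\nabla Y\|_2+\gamma^{-1}\|(\T+cL)Y\|_2\lesssim\ell^C\lambda^{-s}N .
\end{equation}
Since $P_\lambda z^\sharp=P_\lambda z$, we also have $\|Z_\lambda-P_\lambda Y\|_2\lesssim\ell^C\lambda^{-2}$. Combining \eqref{L2}, \eqref{g2} and \eqref{Bcrude}, and using $s\le s_2<2$, we obtain
\[
\frac{d}{dt}\frac12\|Z_\lambda\|_2^2=\langle P_\lambda Y,\mathcal B(u,Y)\rangle+O(\gamma\lambda^{-2s}N^2).
\]

Let $\mu\simeq\ell^{k_2}$, with $k_2$ to be chosen, and let $b=u-P_{\le\mu}u$. The term $\mathcal B(P_{\le\mu}u,Y)$ involves only the frequencies of $Y$ above $\lambda/4$. That part of $Y$ has norm $O(\lambda^{-s}N)$. So by \eqref{v2} and the commutator formula of Lemma \ref{comm},
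\[
\|\mathcal B(P_{\le\mu}u,Y)\|_2\lesssim(\log\mu)^B\lambda^{-s}N .
\]
Write $\sM=P_\lambda^2$. As $b\cdot\nabla$ is skew-adjoint, we arrive at
\begin{equation}\label{dE}
\frac{d}{dt}\frac12\|Z_\lambda\|_2^2=-\mathcal T+O\big(\gamma(\log\mu)^B\lambda^{-2s}N^2\big),\qquad
\mathcal T=\langle\sM Y,b\cdot\nabla Y\rangle+\langle\sM\sa,\sa\cdot\nabla b\rangle .
\end{equation}

\subsection{The algebraic identity}
The next lemma says that $\mathcal T$ is a time derivative along free sound waves.

\begin{lemma}\label{nf}
There is a trilinear form
\[
\mathcal N(f;Y_1,Y_2)=\iiint k(y,y')\big[f(x),Y_1(x-y),Y_2(x-y')\big]\,dy\,dy'\,dx,
\]
acting on a vector field $f$ and two $\R^3$-valued fields, such that
\begin{equation}\label{ker}
\iint|k(y,y')|\,(1+\lambda|y|+\lambda|y'|)\,dy\,dy'\lesssim\ell^C
\end{equation}
and
\begin{equation}\label{id}
\mathcal N(b;LY,Y)+\mathcal N(b;Y,LY)=\mathcal T .
\end{equation}
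The kernel $k$ depends only on $\lambda$ and $k_1$.
\end{lemma}
\begin{proof}
Since $\sa=\nabla\phi$ and $\Div b=0$, integration by parts gives
\[
\langle\sM\sa,\sa\cdot\nabla b\rangle=-\langle\sM\phi,\partial_i\sa^j\partial_jb^i\rangle=\langle\sM\sa,b\cdot\nabla\sa\rangle+\langle\sM\phi,b\cdot\nabla\Delta\phi\rangle .
\]
Hence
\begin{equation}\label{Tsplit}
\mathcal T=\langle\sM\sq,b\cdot\nabla\sq\rangle+\langle\sM\phi,b\cdot\nabla\Delta\phi\rangle+2\langle\sM\sa,b\cdot\nabla\sa\rangle .
\end{equation}
The symbol of $\sM$ has the form $\mathsf m(|\xi|^2/\lambda^2)$ with $\mathsf m\in C_c^\infty(0,\infty)$. Therefore
\[
n(\xi,\xi')=\frac{\sM(\xi)-\sM(\xi')}{|\xi|^2-|\xi'|^2}=\lambda^{-2}\int_0^1\mathsf m'\Big(\frac{\tau|\xi|^2+(1-\tau)|\xi'|^2}{\lambda^2}\Big)d\tau
\]
is smooth. For vector fields $g_1,g_2$ let
\[
\mathcal D(f;g_1,g_2)=\frac1{(2\pi)^4}\iiint e^{ix\cdot(\xi+\xi')}n(\xi,\xi')\,\big(if(x)\cdot\xi'\big)\,\hat g_1(\xi)\cdot\hat g_2(\xi')\,d\xi\,d\xi'\,dx .
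\]
By the definition of $n$,
\begin{equation}\label{Did}
\mathcal D(b;\sa,\Delta\sa)-\mathcal D(b;\Delta\sa,\sa)=\langle\sM\sa,b\cdot\nabla\sa\rangle-\langle\sa,b\cdot\nabla\sM\sa\rangle=2\langle\sM\sa,b\cdot\nabla\sa\rangle .
\end{equation}
For $Y_j=(\sq_j,\sa_j)$ define
\[
\mathcal N(f;Y_1,Y_2)=\langle\sM\Delta^{-1}\Div\sa_1,f\cdot\nabla\sq_2\rangle+\mathcal D(f;\sa_1,\nabla\sq_2)-\mathcal D(f;\nabla\sq_1,\sa_2).
\]
As $LY=(\Delta\phi,\nabla\sq)$, we find
\begin{align*}
\mathcal N(b;LY,Y)&=\langle\sM\sq,b\cdot\nabla\sq\rangle+\mathcal D(b;\nabla\sq,\nabla\sq)-\mathcal D(b;\Delta\sa,\sa),\\
\mathcal N(b;Y,LY)&=\langle\sM\phi,b\cdot\nabla\Delta\phi\rangle+\mathcal D(b;\sa,\Delta\sa)-\mathcal D(b;\nabla\sq,\nabla\sq).
\end{align*}
Now \eqref{id} follows from \eqref{Tsplit} and \eqref{Did}.

Finally, we multiply the symbol of $\mathcal N$ by a smooth cutoff equal to one for $|\xi|,|\xi'|\le8\lambda\ell^{k_1}$. This does not affect \eqref{id}. In the variables $(\xi/\lambda,\xi'/\lambda)$, the new symbol is supported in a ball of radius $O(\ell^{k_1})$, and its derivatives up to order six are $O(\ell^C)$. This gives \eqref{ker}.
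\end{proof}

\subsection{The modified energy}
Set $\mathcal N_\lambda(t)=\mathcal N(b/c;Y,Y)$. By \eqref{v4}, \eqref{Y} and \eqref{ker},
\begin{equation}\label{N1}
|\mathcal N_\lambda|\lesssim\mu^{-1/2}\ell^C\lambda^{-2s}N^2 .
\end{equation}
To differentiate $\mathcal N_\lambda$, we use $\frac d{dt}\int G\,dx=\int(\T G+G\Div v)\,dx$. We have $\|\T(b/c)+(b/c)\Div v\|_\infty\lesssim\gamma\mu^{-1/2}$. Furthermore, with $\T$ acting in the variables $(t,x)$,
\begin{align*}
\T\big(Y(x-y)\big)={}&-c(x)(LY)(x-y)+\big((\T+cL)Y\big)(x-y)\\
&+\big(c(x)-c(x-y)\big)(LY)(x-y)+\big(v(x)-v(x-y)\big)\cdot\nabla Y(x-y).
\end{align*}
By \eqref{mod} and \eqref{Y}, the last three terms have $L^2_x$ norm $O(\gamma\ell^C(1+\lambda|y|)\lambda^{-s}N)$. In the first term, the factor $c(x)$ cancels the denominator of $b/c$. So \eqref{ker} and \eqref{id} give
\begin{equation}\label{N2}
\frac d{dt}\mathcal N_\lambda=-\mathcal T+O\big(\gamma\mu^{-1/2}\ell^C\lambda^{-2s}N^2\big).
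\end{equation}
The exponents $C$ in \eqref{N1} and \eqref{N2} do not depend on $k_2$. We fix $k_2$ so that $\mu^{-1/2}\ell^C\lesssim\ell^{-1}$. With \eqref{dE} we conclude that
\begin{equation}\label{modE}
\Big|\frac d{dt}\Big(\frac12\|Z_\lambda\|_2^2-\mathcal N_\lambda\Big)\Big|\lesssim\gamma(\log\ell)^B\lambda^{-2s}N^2,\qquad|\mathcal N_\lambda|\lesssim\ell^{-1}\lambda^{-2s}N^2 .
\end{equation}

\subsection{End of the proof}
The left sides of \eqref{modE} do not depend on $s$. So at time $t$ we may take
\[
s=s(t)=s_2-(s_2-s_1)\int_0^t\gamma\,d\tau\in[s_1,s_2].
\]
Let $\bar N=1+\sup_{[0,T]}\|z(t)\|_{(s(t))}$, which is finite because $U$ is smooth. Since
\[
\int_0^t\gamma\lambda^{-2s(\tau)}\,d\tau\le\frac{\lambda^{-2s(t)}}{2(s_2-s_1)\ell},
\]
the bounds \eqref{modE} and \eqref{g1} give
\[
\lambda^{s(t)}\|P_\lambda z(t)\|_2\le\|z(0)\|_{(s_2)}+C\Big(\lambda^{s_2-2}+\ell^{-1/2}(\log\ell)^{B/2}\Big)\bar N .
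\]
The last term is at most $\bar N/2$ for $\lambda\ge\lambda_0(M_1,\beta,s_1,s_2)$. For $\lambda<\lambda_0$, and for the $L^2$ norm, we use $\|\partial_tz\|_2\lesssim1$. Altogether
\[
\bar N\le1+\|z(0)\|_{(s_2)}+\tfrac12\bar N+C\lambda_0^2T,
\]
which proves Proposition \ref{propE}.\qed

\section{The proof of Proposition \ref{propS}: Strichartz estimates}\label{s5}
We use Tataru's estimate \cite[Theorem 1.1]{T} in the following form. It is obtained from the admissible pair $(p,\frac{2p}{p-4})$ by rescaling and Bernstein's inequality.

\begin{theorem}[Tataru]\label{tat}
Let $g$ be a Lorentzian metric on $I\times\R^2$, bounded together with its inverse, with $g^{00}=-1$ and $|I|\,\|\partial^2g\|_{L^1(I;L^\infty)}\le1$. For $4<p<\infty$,
\[
\|P_\lambda\phi\|_{L^p(I;L^\infty)}\lesssim\lambda^{-1/p}\Big(\|\partial\phi\|_{L^\infty(I;L^2)}+\|g^{ij}\partial_i\partial_j\phi\|_{L^1(I;L^2)}\Big),
\]
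where $i,j$ run over $0,1,2$.
\end{theorem}

The passage to our rough coefficients follows the method of \cite{BC2,T}.

\begin{lemma}\label{str}
Let $Z=\Pi Z$ have Fourier support in $\lambda/4\le|\xi|\le4\lambda$. For every $\varepsilon>0$, on $[0,T]$,
\[
\|Z\|_{L^4_tL^\infty_x}\lesssim\lambda^{\frac56+\varepsilon}A,\qquad A=\|Z\|_{L^\infty_tL^2_x}+\|(\T+cL)Z\|_{L^1_tL^2_x}.
\]
\end{lemma}
\begin{proof}
Write $Z=(\sq,\nabla\phi)$. It suffices to estimate $\nabla\phi$. Indeed, the second component of $\lambda^{-1}LP_{\le4\lambda}Z$ is $\lambda^{-1}\nabla\sq$, and by Lemma \ref{comm} this field satisfies the same hypotheses, with $A$ multiplied by $O(\ell^B)$.

By \eqref{sym}, \eqref{v2} and Bernstein's inequality with $p\simeq\ell$,
\[
\|\partial P_{\le\lambda}v\|_\infty+\|\partial c\|_\infty+\lambda\|v-P_{\le\lambda}v\|_\infty\lesssim\gamma\ell^B .
\]
Extend $P_{\le\lambda}v$ and $c$ to even, $2T$-periodic functions of time. Convolve them in $(t,x)$ with a nonnegative mollifier at scale $\lambda^{-2/3}$, and call the results $\tilde v$ and $\tilde c$. Let $\tilde\T=\partial_t+\tilde v\cdot\nabla$, and let $g$ be the metric of the operator $-\tilde\T^2+\tilde c^2\Delta$. In $L^1([0,T];L^\infty)$ we have
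\[
\|(\tilde v-v,\tilde c-c)\|\lesssim\lambda^{-2/3}\ell^B,\qquad\|\partial(\tilde v,\tilde c)\|\lesssim\ell^B,\qquad\|\partial^2g\|\lesssim\lambda^{2/3}\ell^B .
\]
Hence $G=(\tilde\T+\tilde cL)Z$ satisfies $\|G\|_{L^1_tL^2_x}\lesssim\lambda^{1/3}\ell^BA$. We can therefore divide $[0,T]$ into $O(\lambda^{1/3}\ell^B)$ intervals $I$ with
\[
|I|\le\lambda^{-1/3},\quad\|\partial^2g\|_{L^1(I;L^\infty)}\le\lambda^{1/3},\quad\|\partial(\tilde v,\tilde c)\|_{L^1(I;L^\infty)}\le1,\quad\|G\|_{L^1(I;L^2)}\le A .
\]
With $\psi=-\tilde c\,\sq$, the equation for $Z$ becomes
\[
\tilde\T\phi-\psi=H_1,\qquad\tilde\T\psi-\tilde c^2\Delta\phi=H_2,\qquad|\nabla H_1|+|H_2|\lesssim|G|+|\partial(\tilde v,\tilde c)|\,|Z| .
\]
On $I$, the homogeneous system is well-posed in $\dot H^1\times L^2$ with a uniform bound. It is equivalent to $(\tilde\T^2-\tilde c^2\Delta)\phi=0$, and the first order terms of this equation are controlled in $L^1(I;L^2)$. Theorem \ref{tat} and Duhamel's formula for the system give $\|\nabla\phi\|_{L^p(I;L^\infty)}\lesssim\lambda^{1-1/p}A$. Summing over the intervals,
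\[
\|\nabla\phi\|_{L^p([0,T];L^\infty)}\lesssim\ell^{B}\lambda^{1-\frac2{3p}}A .
\]
It remains to take $p$ close to $4$ and to use $T\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propS}]
Apply Lemma \ref{str} to $Z_\lambda$, and use \eqref{g1} and \eqref{g3} with $s=s_1$. For large $\lambda$,
\[
\lambda^{1+\alpha}\|P_\lambda z\|_{L^4_tL^\infty_x}\lesssim\lambda^{\alpha+\frac{11}6+2\varepsilon-s_1}\Big(1+\sup_{[0,T]}\|z\|_{(s_1)}\Big)+\lambda^{\alpha-\frac12}.
\]
This is summable in $\lambda$ if $\varepsilon$ is small. The remaining frequencies are bounded by Bernstein's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s6}

\subsection{A reduction to the vorticity equation}
Let
\[
\A_0=\{\tfrac12<|x|<2\},\qquad\A=\{\tfrac14\le|x|\le4\}.
\]
A \emph{ring} is a radial function $\bar\omega\in C_c^\infty(\A_0)$ with zero integral. Its velocity $K*\bar\omega=\Omega(|x|)x^\perp$ is also supported in $\A_0$. From now on $\alpha=\frac18$. Given an integer $m$ and $0<\eta<\sigma<1$, define
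\begin{equation}\label{scales}
A_n=(1+\sigma)^n,\quad r_n=\exp\big(-(1+\eta)^n\big),\quad\Gamma_n=A_nr_n^{m+2},\quad\bar t_n=\frac{\alpha\log(1/r_n)}{2A_n}.
\end{equation}
The times $\bar t_n$ decrease to zero. Given also a function $f^0$ and integers $N\ge n_0$, put
\begin{equation}\label{zeta0}
\zeta^N_0(x)=\sum_{n=n_0}^NA_n\bar\omega(x/r_n)+\frac{\Gamma_{N+1}}{\Gamma_N}A_Nf^0(x/r_N).
\end{equation}
Thus only the smallest ring is perturbed.

\begin{proposition}\label{cascade}
There are an integer $m\ge4$, a ring $\bar\omega$, an $m$-fold symmetric $f^0\in C_c^\infty(\A_0)$ with zero integral, a function $\varphi^*\in C_c^\infty(\R^2\setminus\{0\})$ equal to $e^{-im\theta}$ times a radial function, and constants $0<\eta<\sigma<1$ and $c_0>0$, such that the following holds for all large $n_0$ and all $N\ge n_0$.

Let $b$ be a $C^\infty$, $m$-fold symmetric vector field on $[0,\bar t_{n_0}]\times\R^2$ with
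\begin{equation}\label{flat}
b(t,0)=0,\qquad|\nabla b(t,x)|\le\mathsf g(t)\min\{1,|x|^\alpha\},\qquad\int_0^{\bar t_{n_0}}\mathsf g\,dt\le1 .
\end{equation}
Let $\zeta$ be a $C^\infty$, compactly supported, $m$-fold symmetric solution of
\begin{equation}\label{zeta}
\partial_t\zeta+\Div\big((K*\zeta+b)\zeta\big)=0,\qquad\zeta(0)=\zeta_0^N .
\end{equation}
Then for each $n_0\le n\le N$ there is $t\in[0,\bar t_n]$ with
\[
\Big|\int\zeta(t,r_nx)\varphi^*(x)\,dx\Big|\ge c_0A_n .
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm2} by using Proposition \ref{cascade}}
{\bf Step 1. The data.} Let $\mathsf h(\rho)=\int_0^\rho c^2\,d\rho$ be the enthalpy, and let $H(x)=\int_{|x|}^\infty\Omega(r)^2r\,dr$, so that $H\in C_c^\infty(\R^2)$. For large $n_0$ define $(\bar\rho,\bar v)$ by
\[
\bar v(x)=\sum_{n\ge n_0}A_n\Omega(|x|/r_n)x^\perp,\qquad\mathsf h(\bar\rho(x))=-\sum_{n\ge n_0}A_n^2r_n^2H(x/r_n).
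\]
The terms of the first sum have disjoint supports. So $\partial_r\mathsf h(\bar\rho)=|\bar v|^2/r$, and $(\bar\rho,\bar v)$ is a stationary solution. The $n$-th term of the first sum is $O(A_nr_n^{2-s})$ in $H^s$, and that of the second is $O(A_n^2r_n)$ in $H^2$. Hence $\|\bar v\|_{H^s}+\|\bar\rho\|_{H^2}\to0$ as $n_0\to\infty$, for each $s<2$.

Let $v_0^N=K*\zeta_0^N$, and define $\rho_0^N$ by the second sum restricted to $n\le N$. These data are smooth and $m$-fold symmetric, and they converge to $(\bar\rho,\bar v)$ in $L^2$. Define $\beta$ by $(1+\eta)^\beta=2(1+\sigma)$. Then
\[
A_nr_n^{2/p}=2^{-n}\big(\log(1/r_n)\big)^\beta r_n^{2/p}\le2^{-n}(\beta p)^\beta .
\]
So for large $n_0$, all these data satisfy \eqref{data} with $s=2$ and $M_0=1$. By Proposition \ref{smooth}, the smooth solutions $(\rho^N,v^N)$ exist on an interval $[0,T_0]$, and $\|\nabla a^N\|_{L^4_tC^\alpha_x}\le C$. Here $T_0$ and $C$ do not depend on $N$ or $n_0$.

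As in the proof of Theorem \ref{thm1}, a subsequence converges locally uniformly to a strong solution $(\rho,v)$ with datum $(\bar\rho,\bar v)$. It has properties (1) and (2) of Theorem \ref{thm1} with $s=2$. By (1) and the equations, $\partial(\rho,v)\in L^\infty_tL^p_x$ for all $2\le p<\infty$. The solution is compactly supported, by weak-strong uniqueness in cones \cite[Theorem 5.2.1]{Da} applied to the state at rest.

{\bf Step 2. Removing the dilation.} Fix $N$ and drop it from the notation. The smooth solution is $m$-fold symmetric, by uniqueness. So $a(t,0)=0$, and the symmetric matrix $\nabla a(t,0)$ commutes with the rotation by $2\pi/m$. Since $m\ge3$, it is a multiple $d(t)$ of the identity. Put
\[
D(t)=\exp\int_0^td(\tau)\,d\tau,\qquad t'=\int_0^tD^{-2}d\tau,\qquad\zeta(t',y)=D^2\omega(t,Dy).
\]
As $\int\gamma\,dt\le1$, we have $e^{-1}\le D\le e$. The vorticity equation gives
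\[
\partial_{t'}\zeta+\Div_y\big(D\,(v(t,Dy)-d(t)Dy)\,\zeta\big)=0,
\]
and $Du(t,Dy)=K*\zeta$. Thus $\zeta$ solves \eqref{zeta} with
\[
b(t',y)=D\big(a(t,Dy)-d(t)Dy\big),\qquad|\nabla b|\le C\|\nabla a(t)\|_{C^\alpha}\min\{1,|y|^\alpha\}.
\]
If $n_0$ is large, then $e^2\bar t_{n_0}\le T_0$, and \eqref{flat} holds by H\"older's inequality in time.

{\bf Step 3. The limit is not radial.} Fix $n\ge n_0$. By Proposition \ref{cascade}, for each $N\ge n$ there are $t\le e^2\bar t_n$ and $D\in[e^{-1},e]$ with
\begin{equation}\label{gap}
\Big|\int\omega^N(t,Dr_nx)\varphi^*(x)\,dx\Big|\ge e^{-2}c_0A_n .
\end{equation}
Along a further subsequence, $t$ and $D$ converge. After an integration by parts, the locally uniform convergence of $v^N$ shows that \eqref{gap} also holds for $\omega=\curl v$, at some time $t\le e^2\bar t_n$. The integral vanishes for the radial function $\curl\bar v$.

Let $(\rho^\vartheta,v^\vartheta)$ be the rotation of $(\rho,v)$ by the angle $2\pi\vartheta/m$. It has the same datum, and the rotation multiplies the nonzero integral in \eqref{gap} by $e^{-2\pi i\vartheta}$. Since $\bar t_n\to0$, this proves (3). Finally, the scaling $(t,x)\mapsto\frac{T_0}{T}(t,x)$ changes the time of existence to $T$. As $T_0$ does not depend on $n_0$, the smallness of the datum is preserved.\qed

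\section{An unstable ring}\label{s7}

\subsection{Linear theory}
Given $m$ and a ring $\bar\omega$, let $X$ be the space of complex-valued $m$-fold symmetric functions in $L^2(\A)$, extended by zero. The linearized Euler operator on $X$ is
\[
\mathcal Lf=-\Omega\partial_\theta f+\mathcal Kf,\qquad\mathcal Kf=-(K*f)\cdot\nabla\bar\omega .
\]
We also need the multipole moment $\mathsf Q(f)=\int r^me^{-im\theta}f\,dx$. As in \cite{CFMS}, we obtain the instability by smoothing a piecewise constant profile.

\begin{proposition}\label{lin}
There are $m\ge4$, a ring $\bar\omega$, a number $\Lambda$ with $\re\Lambda=1$, and functions $\varphi\in C_c^\infty(\A_0)$ and $\varphi^*\in C_c^\infty(\{\frac18<|x|<8\})$, of angular modes $m$ and $-m$ respectively, with the following properties. Write $\fl(f)=\int f\varphi^*dx$.
\begin{enumerate}
\item $\mathcal L\varphi=\Lambda\varphi$ and $\fl(\varphi)=1$. For real $f\in X$ and $t\ge0$,
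\begin{equation}\label{semi}
\big\|e^{t\mathcal L}f-2\re\big(\fl(f)e^{\Lambda t}\varphi\big)\big\|_{H^{-1}}\le Ce^{2t/3}\|f\|_{H^{-1}} .
\end{equation}
\item $\mathsf Q(\varphi)\ne0$. There is $\varkappa\ne0$ such that, for every $f\in C_c^\infty(\{|x|<\frac14\})$,
\begin{equation}\label{couple}
\fl\big(\Div(\bar\omega\,K*f)\big)=\varkappa\,\mathsf Q(f).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1. The profile.} Use the variable $y=m\log r$. Let $\chi\ge0$ be a smooth function supported in $[-1,1]$ with integral one, and let
\[
(y_1,y_2,y_3)=(-\tfrac32,0,\tfrac32),\qquad(\mu_1,\mu_2,\mu_3)=(e^{3/m},-1-e^{3/m},1).
\]
For $0<\varepsilon<\frac12$, define $\bar\omega$ to vanish near the origin and to satisfy
\[
\frac{d\bar\omega}{dy}=\mathsf w(y)=\sum_{j=1}^3\frac{\mu_j}\varepsilon\chi\Big(\frac{y-y_j}\varepsilon\Big).
\]
Since $\sum\mu_j=\sum\mu_je^{2y_j/m}=0$, this is a ring. Its angular velocity is given by
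\[
\mathsf U(y):=m\Omega=\frac m2\int_{y'<y}\big(1-e^{-2(y-y')/m}\big)\mathsf w(y')\,dy' .
\]

{\bf Step 2. The eigenvalues.} The operator $\mathcal L$ preserves angular modes and vanishes on radial functions. Let $k\ge1$ and $f=F(r)e^{ikm\theta}$. Then
\[
\Delta^{-1}f=-\frac{e^{ikm\theta}}{2km}\int e^{-k|y-y'|}F(r')\,r'dr' .
\]
Hence, on functions of the form $F=g\,\bar\omega_r/r$, the operator $\mathcal L$ acts as $g\mapsto-i\mathcal M_kg$, where
\[
\mathcal M_kg=k\mathsf Ug+\frac12\int e^{-k|y-y'|}g(y')\mathsf w(y')\,dy'\qquad\text{on }L^2(|\mathsf w|dy).
\]
Every generalized eigenfunction of $\mathcal L$ in this mode, for an eigenvalue with positive real part, has this form with $g$ bounded. This follows by induction on its order, because $\mathcal Kf$ contains the factor $\bar\omega_r$.

The weight $\mathsf w$ has a fixed sign on each of the three layers. So $\mathcal M_k$ is the sum of a self-adjoint operator and of the interactions between different layers. The norm of the latter is at most
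\[
\frac12\max_i\sum_{j\ne i}|\mu_i\mu_j|^{1/2}e^{-k(|y_i-y_j|-2\varepsilon)} .
\]
For $k=2$ this tends to $\sqrt2e^{-3}<\frac1{10}$ as $m\to\infty$ and $\varepsilon\to0$, and it decreases in $k$. So for large $m$ and small $\varepsilon$, the spectra of all $\mathcal M_k$ with $k\ge2$ lie in $|\im|\le\frac1{10}$.

For $k=1$, identify $L^2(|\mathsf w|dy)$ with $L^2(\chi\,d\xi)^3$ through $y=y_j+\varepsilon\xi$. As $m\to\infty$ and $\varepsilon\to0$, we have $(\mu_j)\to(1,-2,1)$, and $\mathsf U$ tends to $0,\frac32,0$ on the three layers. So $\mathcal M_1$ converges in norm. On triples of functions with mean zero, the limit is multiplication by $(0,\frac32,0)$. On triples of constants it is the matrix
\[
\begin{pmatrix}\frac12&-E&\frac12E^2\\[2pt]\frac12E&\frac12&\frac12E\\[2pt]\frac12E^2&-E&\frac12\end{pmatrix},\qquad E=e^{-3/2}.
\]
Its eigenvalues are $\frac12(1-E^2)$ and $\frac12+\frac14E^2\pm iE\sqrt{1-E^2/16}$, and $E\sqrt{1-E^2/16}>\frac15$. We fix $m$ large and $\varepsilon$ small. By perturbation theory, the spectrum of $\mathcal M_1$ in $\im>\frac1{10}$ is then a single algebraically simple eigenvalue $\varpi$, and $\im\varpi>\frac15$.

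Multiply $\bar\omega$ by a positive constant so that $\Lambda=-i\varpi$ has real part $1$; the quantities $\mathsf w,\mathsf U,\varpi$ are scaled accordingly. Negative modes are obtained by conjugation. So the generalized eigenfunctions of $\mathcal L$ with eigenvalue in $\re>\frac12$ are spanned by one eigenfunction $\varphi=g\,\bar\omega_rr^{-1}e^{im\theta}$ and its conjugate.

{\bf Step 3. The coupling.} Let $\psi(y)=\frac12\int e^{-|y-y'|}g\mathsf w\,dy'$. The eigenvalue equation says that $g=\psi/(\varpi-\mathsf U)$, and we use this formula to define $g$ for all $y$. Then $\psi$ is a nonzero solution of the linear equation
\[
-\psi''+\psi=\frac{\mathsf w}{\varpi-\mathsf U}\,\psi,
\]
whose coefficients are smooth. So $\psi$ and $\varphi$ are smooth, and $\psi$ does not vanish on any half-line. Evaluating $\psi$ for large $\pm y$, we get
\begin{equation}\label{nonzero}
\int e^{\pm y}g\mathsf w\,dy\ne0 .
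\end{equation}
In particular, $\mathsf Q(\varphi)=2\pi\int e^yg\mathsf w\,dy\neq0$.

Let $\varphi^*=c'ge^{-im\theta}$ on $\A$, with a constant $c'\neq0$, and cut it off radially outside $\A$. For $f=Fe^{im\theta}\in X$, the symmetry of the kernel gives
\[
\fl(\mathcal Lf)=-2\pi ic'\int(\mathsf Ug+\psi)F\,r\,dr=\Lambda\fl(f).
\]
On the other modes both sides vanish.

The operator $\mathcal L$ is a compact perturbation of a skew-adjoint operator. So the essential growth bound of $e^{t\mathcal L}$ is at most zero. By \cite[Sections IV.2 and V.3]{EN}, there is a projection $\mathsf P$ onto the span of $\varphi,\bar\varphi$ that commutes with the semigroup, such that $\|e^{t\mathcal L}(1-\mathsf P)\|_{X\to X}\le Ce^{2t/3}$. On the kernel of $\mathsf P$ the operator $\mathcal L-\Lambda$ is invertible, so $\fl$ vanishes there. As $\fl\ne0$ and $\fl(\bar\varphi)=0$, we have $\fl(\varphi)\ne0$. We choose $c'$ so that $\fl(\varphi)=1$. Then $\mathsf Pf=2\re(\fl(f)\varphi)$ for real $f$.

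If $f$ is supported in $|x|<\frac14$, the mode $m$ of $\Delta^{-1}f$ on $\A$ is $-\frac1{4\pi m}\mathsf Q(f)r^{-m}e^{im\theta}$. This gives \eqref{couple} with $\varkappa=\frac i2c'\int e^{-y}g\mathsf w\,dy$, which is nonzero by \eqref{nonzero}.

{\bf Step 4. The estimate in $H^{-1}$.} The group $\mathcal S(t)=e^{-t\Omega\partial_\theta}$ has norm $O(1+t)$ on $H^{-1}$. For $f\in X$ we have $\|\mathcal Kf\|_2+\|\mathsf Pf\|_2\le C\|f\|_{H^{-1}}$. Now \eqref{semi} follows by applying $1-\mathsf P$ to
\[
e^{t\mathcal L}f=\mathcal S(t)f+\int_0^te^{(t-\tau)\mathcal L}\mathcal K\mathcal S(\tau)f\,d\tau .\qedhere
\]
\end{proof}

From now on, these objects are fixed and $f^0=\re\varphi/\|\re\varphi\|_\infty$. Note that $\fl(f^0)\ne0$. Constants $C$ depend only on these objects.

\subsection{Response to an exterior field}
Let $V$ be a $C^\infty$, $m$-fold symmetric vector field. Let $\bar\omega+f$ be a real, $C^\infty$, compactly supported, $m$-fold symmetric solution of
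\begin{equation}\label{one}
\partial_tf+\Div\big((K*(\bar\omega+f)+V)(\bar\omega+f)\big)=0,
\end{equation}
with $f(0)$ supported in $\A_0$. Set $E(t)=\|V(t)\|_{C^1(\A)}$ and
\begin{equation}\label{IJ}
\begin{gathered}
I(t)=\|f(0)\|_\infty+\int_0^te^{-\tau}E\,d\tau,\qquad J(t)=e^tI(t),\\
\mathsf c(t)=\fl(f(0))-\int_0^te^{-\Lambda\tau}\fl\big(\Div(\bar\omega V)\big)\,d\tau .
\end{gathered}
\end{equation}
Thus $|\mathsf c|\le CI$. The next proof controls the velocity by the semigroup and the vorticity by transport, as in the work of Bardos--Guo--Strauss \cite{BGS} and Lin \cite{Lin}.

\begin{lemma}\label{resp}
There is $\epsilon_0\in(0,1)$ such that the following holds as long as $J(t)\le\epsilon_0$.
\begin{enumerate}
\item $\|f(t)\|_\infty\le CJ(t)$. Particles starting in $|x|\le2$ stay in $|x|\le3$, and particles starting in $|x|\ge\frac12$ stay in $|x|\ge\frac13$. In particular $f(t)$ is supported in $\A$.
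\item For every $t^\circ\in[0,t]$,
\[
\big\|f(t)-2\re\big(\mathsf c(t)e^{\Lambda t}\varphi\big)\big\|_{H^{-1}}\le C\Big(J(t)^2+e^{-(t-t^\circ)/3}J(t)+e^t\big(I(t)-I(t^\circ)\big)\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We may add an arbitrarily small positive constant to $I$, so assume $I>0$. Note that
\[
\int_0^te^{t-\tau}E\,d\tau\le J(t),\qquad\int_0^tJ\,d\tau\le J(t),\qquad\int_0^te^{t-\tau}(J^2+EJ)\,d\tau\le2J(t)^2 .
\]
Suppose that, up to time $t$, $f$ is supported in $\A$ and $\|f\|_\infty\le C_1J$, where $C_1\ge2$. Equation \eqref{one} reads
\[
\partial_tf=\mathcal Lf-\Div(\bar\omega V)-\Div\big((K*f+V)f\big).
\]
The last term is $O(C_1^2(J^2+EJ))$ in $H^{-1}$. By Duhamel's formula and \eqref{semi},
\begin{equation}\label{duh}
\big\|f(t)-2\re\big(\mathsf c(t)e^{\Lambda t}\varphi\big)\big\|_{H^{-1}}\le CC_1^2J^2+Ce^{2t/3}\Big(\|f(0)\|_\infty+\int_0^te^{-2\tau/3}E\,d\tau\Big).
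\end{equation}
In particular $\|f\|_{H^{-1}}\le C(1+C_1^2\epsilon_0)J$.

Along a particle path, the derivative of $f$ is $-(K*f+V)\cdot\nabla\bar\omega-(\bar\omega+f)\Div V$. Splitting $K$ into a part with small $L^1$ norm and a smooth part gives $|K*f|\le\varepsilon\|f\|_\infty+C_\varepsilon\|f\|_{H^{-1}}$ on $\A$. Hence
\[
\|f(t)\|_\infty\le\big(C\varepsilon C_1+C_\varepsilon(1+C_1^2\epsilon_0)\big)J(t).
\]
We choose $\varepsilon$ small, then $C_1$ large, and then $\epsilon_0$ small, so that the right side is at most $\frac12C_1J$. In $\A$ the radial velocity is $O(C_1J+E)$, and its time integral is $O(C_1\epsilon_0)$. For small $\epsilon_0$, this gives the assertion on particles and improves the assumption on the support. So (1) follows by continuity. Part (2) follows from \eqref{duh} by splitting the integral at $t^\circ$.
\end{proof}

We also record the field that a symmetric vorticity induces away from its support.

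\begin{lemma}\label{far}
Let $f\in C_c^\infty$ be $m$-fold symmetric with zero integral, and let $j\in\{0,1\}$. Then
\begin{align}
|\nabla^jK*f(x)|&\le C|x|^{-m-1-j}\int|y|^m|f|\,dy&&\text{if }\operatorname{supp}f\subset\{|y|\le|x|/2\},\label{far1}\\
|\nabla^jK*f(x)|&\le C|x|^{-m-1-j}\|f\|_{H^{-1}}&&\text{if }\operatorname{supp}f\subset\A,\ |x|\ge10,\label{far2}\\
|\nabla^jK*f(x)|&\le C|x|^{m-1-j}\int|y|^{-m}|f|\,dy&&\text{if }\operatorname{supp}f\subset\{|y|\ge2|x|\}.\label{far3}
\end{align}
\end{lemma}
\begin{proof}
Identify $\R^2$ with $\mathbb C$. For $|y|<|x|$ we have $\log|x-y|=\log|x|-\re\sum_{k\ge1}k^{-1}(y/x)^k$. After integration against $f(y)$, the terms with $k<m$ vanish, and this gives \eqref{far1} and \eqref{far2}. For \eqref{far3}, exchange the roles of $x$ and $y$ in the expansion.
\end{proof}

\section{Proof of Proposition \ref{cascade}}\label{s8}

\subsection{Setting of the induction}
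The constant $\sigma$ is chosen below; it is small and depends only on the objects of Section \ref{s7}. Then $\eta<\sigma$ is chosen so that
\begin{equation}\label{eta}
(m+2)\eta\,\frac{1+\sigma}{\sigma-\eta}<\frac\alpha2 .
\end{equation}
Constants $C$ do not depend on $\sigma$ or $\eta$. We write $o(1)$ for quantities that tend to zero as $n_0\to\infty$, with $\sigma,\eta$ fixed, uniformly in all other parameters. Put $\delta_n=r_{n+1}/r_n=r_n^\eta$. Since $\log(\Gamma_l/\Gamma_{l+1})\le(m+2)\eta(1+\eta)^l$, \eqref{eta} gives
\begin{equation}\label{sumt}
\sum_{l\ge n}A_l^{-1}\log(\Gamma_l/\Gamma_{l+1})<\bar t_n .
\end{equation}

Write $\zeta=\sum_{n=n_0}^N\zeta_n$, where $\zeta_n$ solves the continuity equation with velocity $K*\zeta+b$, and $\zeta_n(0)$ is the part of $\zeta_0^N$ in $r_n\A_0$. We call $\zeta_n$ the $n$-th ring. It is $m$-fold symmetric and has zero integral. By \eqref{flat}, $\|\zeta_n\|_1\le CA_nr_n^2$ and $\|\zeta_n\|_\infty\le CA_n$, so that
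\begin{equation}\label{speed}
\|K*\zeta_n\|_\infty\le CA_nr_n .
\end{equation}
Let $\bar\zeta_n=A_n\bar\omega(\cdot/r_n)$, and define
\begin{gather*}
f_n(t,x)=A_n^{-1}(\zeta_n-\bar\zeta_n)(t,r_nx),\qquad Q_n(t)=\int|x|^m|\zeta_n-\bar\zeta_n|\,dx,\\
V_n(t,x)=\frac1{A_nr_n}\Big(b+\sum_{k\ne n}K*\zeta_k\Big)(t,r_nx).
\end{gather*}
In the time variable $A_nt$, the function $f_n$ solves \eqref{one} with the field $V_n$. Let $E_n,I_n,J_n,\mathsf c_n$ be the quantities in \eqref{IJ}, regarded as functions of $t$. Thus $J_n=e^{A_nt}I_n$ and $J_n'=A_n(J_n+E_n)$.

Let $t_n$ be the first time at which $J_n=\epsilon_0$, and let $t_n=\bar t_{n_0}$ if there is no such time. Put $t_{N+1}=0$. By Lemma \ref{resp} and the monotonicity of $I_n$,
\begin{equation}\label{past}
Q_n(t)\le C\Gamma_nJ_n(t)\le C\Gamma_ne^{A_n(t-t')}\qquad\text{for }t\le t'\le t_n .
\end{equation}

We prove the following statements by downward induction on $n$. The positive constants $c_*,C_*$ do not depend on $\sigma$.
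\begin{enumerate}
\item[(i)] $t_{n+1}<t_n<t_k$ for $n_0\le k<n$, and $A_n(t_n-t_{n+1})\le\log(\Gamma_n/\Gamma_{n+1})$.
\item[(ii)] For $t_{n+1}\le t\le t_n$, the rings $k>n$ are supported in the disc
\[
|x|\le Cr_{n+1}\big(1+A_{n+1}(t-t_{n+1})\big)\le r_n/8 .
\]
\item[(iii)] $A_n(t_n-t_{n+1})\ge\sigma^{-2}$, and there is $h_n\in\mathbb C$ with $c_*\le|h_n|\le C$ such that
\[
\big\|f_n(t_n+\tau/A_n)-2\re\big(h_ne^{\Lambda\tau}\varphi\big)\big\|_{H^{-1}}\le C_*e^{2\tau}\qquad\text{for }-\sigma^{-2}\le\tau\le0 .
\]
\end{enumerate}

These statements imply the proposition. Indeed, $t_n\le\bar t_n$ by (i) and \eqref{sumt}. By (iii),
\[
\fl\big(f_n(t_n+\tau/A_n)\big)=h_ne^{\Lambda\tau}+O(e^{2\tau}).
\]
For a suitable fixed $\tau<0$, which is admissible if $\sigma$ is small, the modulus of this quantity is at least $c_0=\frac12c_*e^\tau$. At that time no other ring meets $\{r_n/8<|x|<8r_n\}$, by (i), (ii) and Lemma \ref{resp}. Also $\fl(\bar\omega)=0$. So the integral in Proposition \ref{cascade} equals $A_n\fl(f_n)$.

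\subsection{The inductive step}
Let $n_0\le n\le N$, and assume (i)--(iii) for all indices in $(n,N]$. If $n=N$, nothing is assumed, and all sums over smaller rings are empty. Put
\[
\hat t=t_{n+1}+A_n^{-1}\log\frac{\Gamma_n}{\Gamma_{n+1}},\qquad\Theta=e^{-A_n\hat t}=\frac{\Gamma_{n+1}}{\Gamma_n}e^{-A_nt_{n+1}},\qquad t^*=\min\{\hat t,t_{n_0},\dots,t_n\}.
\]
Then $t^*>t_{n+1}$. By \eqref{sumt}, $\hat t<\bar t_n\le\bar t_i$ for all $i\le n$. Hence
\begin{equation}\label{sound}
r_i^\alpha e^{A_i\hat t}\le r_i^{\alpha/2}=o(1)\quad(i\le n),\qquad\text{and in particular}\qquad r_n^\alpha=o(\Theta).
\end{equation}
This is why the field $b$ will be negligible. In Steps 1--3 we work on $[0,t^*]$, where Lemma \ref{resp} applies to all rings $k\le n$.

{\bf Step 1. Confinement of the smaller rings.} Up to time $t_{n+1}$, the rings $k>n$ lie in $|x|\le3r_{n+1}$, by Lemma \ref{resp} for the ring $n+1$. Afterwards, as long as one of their particles is in $|x|\le r_n/8$, the bounds \eqref{speed}, \eqref{flat} and \eqref{far3} give
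\[
\frac{d|x|}{dt}\le CA_{n+1}r_{n+1}+\Big(\mathsf g+C\sum_{k\le n}\frac{r_n}{r_k}A_kJ_k\Big)|x| .
\]
Since $\int_0^{t^*}A_kJ_k\,dt\le\epsilon_0$, the time integral of the bracket is at most $C$. Also $r_{n+1}A_{n+1}\bar t_n=o(r_n)$. So Gronwall's inequality proves (ii) on $[t_{n+1},t^*]$.

Let $\Phi(\tau)=e^\tau$ for $\tau\le0$ and $\Phi(\tau)=(1+\tau)^m$ for $\tau\ge0$. For $j>n$ put
\[
\Psi_j(t)=\Gamma_j\Phi\big(A_j(t-t_j)\big).
\]
If $k>n$ and $t\le t_k$, then $Q_k\le C\Psi_k$ by \eqref{past}. If $j>n$ and $t_j\le t\le\min\{t_{j-1},t^*\}$, then $\sum_{k\ge j}Q_k\le C\Psi_j$, by (ii) for the index $j-1$ and the bound on $\|\zeta_k\|_1$. Hence
\begin{equation}\label{Qsum}
\sum_{k>n}Q_k\le C\sum_{j>n}\Psi_j\quad\text{on }[0,t^*],\qquad\sum_{k>n+1}Q_k\le C\sum_{j>n+1}\Psi_j\quad\text{on }[0,t_{n+1}].
\end{equation}
A direct integration gives
\[
\frac{A_n}{\Gamma_n}\int_0^\infty e^{-A_nt}\Psi_j\,dt\le\frac{\Gamma_j}{\Gamma_n}e^{-A_nt_j}\Big(\frac1\sigma+C\Big(\frac{A_j}{A_n}\Big)^m\Big).
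\]
By (i), $A_n(t_l-t_{l+1})\le(1-\frac\sigma2)\log(\Gamma_l/\Gamma_{l+1})$ for $l>n$. Therefore
\[
\frac{\Gamma_j}{\Gamma_n}e^{-A_nt_j}\le\Theta\Big(\frac{\Gamma_j}{\Gamma_{n+1}}\Big)^{\sigma/2},
\]
and we obtain
\begin{equation}\label{deep}
\frac{A_n}{\Gamma_n}\int_0^\infty e^{-A_nt}\Psi_{n+1}\,dt\le\frac{C\Theta}\sigma,\qquad\sum_{j>n+1}\frac{A_n}{\Gamma_n}\int_0^\infty e^{-A_nt}\Psi_j\,dt=o(\Theta).
\end{equation}

{\bf Step 2. The larger rings stay quiet.} For $k\ne i$ the field $K*\bar\zeta_k$ vanishes on $r_i\A$. So Step 1, Lemma \ref{far} and \eqref{flat} give, for $i\le n$,
\begin{equation}\label{Ei}
E_i\le C\sum_{k<i}\Big(\frac{r_i}{r_k}\Big)^{m-2}J_k+\frac C{\Gamma_i}\sum_{k>i}Q_k+\frac{Cr_i^\alpha}{A_i}\mathsf g .
\end{equation}
The three terms bound the fields of the larger rings, of the smaller rings, and $b$.

Let $\mathcal J_i=\sum_{k\le i}(r_i/r_k)J_k$. We differentiate $\mathcal J_i$, use \eqref{Ei} for each $E_k$, and use $Q_l\le C\Gamma_lJ_l$ for $l\le i$. Since $m\ge4$, the coefficient of $(r_i/r_l)J_l$ in the result is at most
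\[
A_l+C\sum_{k>l}A_k\Big(\frac{r_k}{r_l}\Big)^{m-3}+CA_l\sum_{k<l}\Big(\frac{r_l}{r_k}\Big)^{m+3}\le A_l(1+C\delta_{l-1}).
\]
For $l<i$ this is at most $A_i$. Hence
\[
\mathcal J_i'\le A_i(1+C\delta_{i-1})\mathcal J_i+\frac{CA_i}{\Gamma_i}\sum_{k>i}Q_k+Cr_i^\alpha\mathsf g .
\]
As $\delta_{i-1}A_i\bar t_i=o(1)$, it follows that
\begin{equation}\label{calJ}
\mathcal J_i(t)\le Ce^{A_it}\Big(\|f_i(0)\|_\infty+\frac{A_i}{\Gamma_i}\int_0^te^{-A_it'}\sum_{k>i}Q_k(t')\,dt'+r_i^\alpha\Big).
\end{equation}
Here $f_i(0)=0$, unless $i=n=N$, in which case $\|f_N(0)\|_\infty=\Theta$. For $i=n$, the bounds \eqref{sound}, \eqref{Qsum} and \eqref{deep} give
\begin{equation}\label{calJn}
\mathcal J_n(t)\le C\sigma^{-1}\Theta e^{A_nt}.
\end{equation}

Now let $i<n$. By \eqref{past}, the rings $i<k\le n$ contribute at most $C\sigma^{-1}\sum_{k>i}\Gamma_k/\Gamma_i$ to \eqref{calJ}. By \eqref{Qsum}, \eqref{deep} and $e^{A_i(t-t')}\le e^{A_n(\hat t-t')}$, the rings $k>n$ contribute at most $C\sigma^{-1}\Gamma_n/\Gamma_i$. With \eqref{sound} we get $J_i(t^*)=o(1)$. Therefore $t^*<t_i$ for all $i<n$, and $t^*=\min\{\hat t,t_n\}$.

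{\bf Step 3. The resonant transfer.} We split $V_n=V'+V''$ on $\A$. For $t\le t_{n+1}$, let $V'$ be the contribution of the ring $n+1$. For $t>t_{n+1}$, let it be the contribution of all rings $k>n$. By Step 1 and \eqref{far1},
\begin{equation}\label{Vp}
\|V'\|_{C^1(\A)}\le C\,\frac{\Gamma_{n+1}}{\Gamma_n}\,\Phi(\tau),\qquad\text{where }\tau=A_{n+1}(t-t_{n+1}).
\end{equation}
The first sum in \eqref{Ei}, for $i=n$, is at most $C\delta_{n-1}\mathcal J_n$. So \eqref{calJn}, \eqref{Qsum}, \eqref{deep} and \eqref{sound} show that
\begin{equation}\label{Vpp}
A_n\int_0^{t^*}e^{-A_nt}\|V''\|_{C^1(\A)}\,dt\le C\sigma^{-1}\delta_{n-1}A_n\bar t_n\Theta+o(\Theta)+Cr_n^\alpha=o(\Theta).
\end{equation}

Suppose that $n<N$. For $-\sigma^{-2}\le\tau\le0$, we insert (iii) for the ring $n+1$ into \eqref{far2} and \eqref{couple}. Since $\mathsf Q(\bar\varphi)=0$, this gives
\begin{align*}
\|V'\|_{C^1(\A)}&\le\frac{\Gamma_{n+1}}{\Gamma_n}\Big(C_1|h_{n+1}|e^\tau+O(e^{2\tau})\Big),\\
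\fl\big(\Div(\bar\omega V')\big)&=\frac{\Gamma_{n+1}}{\Gamma_n}\Big(\varkappa\mathsf Q(\varphi)h_{n+1}e^{\Lambda\tau}+O(e^{2\tau})\Big),
\end{align*}
where $C_1$ depends only on $\varphi$ and $m$. We integrate these against the weights in \eqref{IJ}, using
\[
A_n(t-t_{n+1})=\frac\tau{1+\sigma},\qquad\int_{-\infty}^0e^{\Lambda\tau-\Lambda\tau/(1+\sigma)}\frac{d\tau}{1+\sigma}=\frac1{\Lambda\sigma}.
\]
The errors $O(e^{2\tau})$ contribute $O(\Theta)$. By \eqref{Vp}, the range $\tau>0$ also contributes $O(\Theta)$. The range $\tau<-\sigma^{-2}$ contributes $O(\Theta\sigma^{-1}e^{-1/(2\sigma)})=O(\Theta)$. Together with \eqref{Vpp}, we find for $t_{n+1}\le t\le t^*$ that
\[
I_n(t)\le\Theta\Big(\frac{C_1|h_{n+1}|}\sigma+C\Big),\qquad|\mathsf c_n(t)|\ge\Theta\Big(\frac{c_1|h_{n+1}|}\sigma-C\Big),\qquad c_1=\Big|\frac{\varkappa\mathsf Q(\varphi)}\Lambda\Big|>0 .
\]
If $n=N$, then $V'=0$, and \eqref{Vpp} gives $\Theta\le I_N\le(1+o(1))\Theta$ and $\mathsf c_N=(\fl(f^0)+o(1))\Theta$.

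We now define
\[
c_*=\tfrac12\epsilon_0\min\{c_1/C_1,\ |\fl(f^0)|\}.
\]
Since $|h_{n+1}|\ge c_*$ and $|\mathsf c_n|\le CI_n$, we can fix $\sigma$ so small that in both cases
\begin{equation}\label{ratio}
\Theta\le I_n(t)\le\frac{C\Theta}\sigma,\qquad|\mathsf c_n(t)|\ge\frac{c_*}{\epsilon_0}I_n(t)\qquad\text{for }t_{n+1}\le t\le t^* .
\end{equation}
The ratio $|\mathsf c_n|/I_n$ is thus restored at each step, and does not deteriorate along the cascade.

{\bf Step 4. Closing the induction.} If $t^*=\hat t$, then \eqref{ratio} gives $J_n(t^*)\ge1>\epsilon_0$, which is impossible. So $t^*=t_n<\hat t$ and $J_n(t_n)=\epsilon_0$. With Steps 1 and 2, this proves (i) and (ii).

By \eqref{ratio}, $A_n(\hat t-t_n)\le\log(C/\sigma)$, whereas $A_n(\hat t-t_{n+1})\to\infty$ as $n_0\to\infty$. Let $t^\circ=\frac12(t_{n+1}+\hat t)$. Then both $A_n(t^\circ-t_{n+1})$ and $A_n(t_n-t^\circ)$ tend to infinity. So \eqref{Vp}, \eqref{Vpp} and \eqref{ratio} give
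\begin{equation}\label{tail}
e^{A_nt_n}\big(I_n(t_n)-I_n(t^\circ)\big)=o(1).
\end{equation}
Put $h_n=\mathsf c_n(t_n)e^{\Lambda A_nt_n}$. By \eqref{ratio}, $c_*\le|h_n|\le C$. Let $t=t_n+\tau/A_n$ with $-\sigma^{-2}\le\tau\le0$. Then $J_n(t)\le\epsilon_0e^\tau$ and $A_n(t-t^\circ)\to\infty$, and \eqref{tail} gives $e^{A_nt}|\mathsf c_n(t)-\mathsf c_n(t_n)|=o(1)$. By Lemma \ref{resp}(2) and \eqref{tail},
\[
\big\|f_n(t)-2\re\big(h_ne^{\Lambda\tau}\varphi\big)\big\|_{H^{-1}}\le C\epsilon_0^2e^{2\tau}+o(1),
\]
where $C$ is the constant of that lemma. Since $\sigma$ is fixed, the term $o(1)$ is at most $e^{2\tau}$ when $n_0$ is large. This proves (iii) with $C_*=C\epsilon_0^2+1$. The proof of Proposition \ref{cascade}, and hence of Theorem \ref{thm2}, is complete.\qed

\end{document}
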